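\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\mR}{\mathbb{R}}
\newcommand{\mC}{\mathbb{C}}
\newcommand{\mE}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}
\title{Fermionic harmonic analysis and Yang's conjecture\\ on reduced density matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the norm of the exterior product $\Lambda^a\times\Lambda^b\to\Lambda^{a+b}$ on $\mC^{a+b+c}$ for every degree $a$, when $b$ and $c$ are even and at least $10^{10}a^5$. It is a ratio of Fischer norms of powers of the radius, evaluated in negative dimension. We also find all extremal forms. Equivalently, the largest eigenvalue of the $K$-particle reduced density matrix of $N$ fermions in $d$ modes is maximal for Yang's pairing states, and for $K\ge2$ only for these, when $N-K$ and $d-N$ are even and at least $10^{10}K^5$. This proves Yang's conjecture for every order $K$ in the regime of many particles and many holes. The main step shows that an extremal form of odd degree is exactly divisible by a vector.
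\end{abstract}

\noindent\textbf{MSC 2020 :} 15A75, 81V74, 17B10\\
\textbf{Keywords :} Grassmann algebra, Howe dual pair, Fischer decomposition, reduced density matrix, pairing state, Hadamard--Schwarz inequality

\section{Introduction}

Harmonic analysis on the superspace $\mR^{m|2n}$ is governed by the copy of $\mathfrak{sl}_2$ generated by the Laplace operator and the squared radius. Coulembier \cite{Cou} showed that its Howe dual partner is the full superalgebra $\mathfrak{osp}(m|2n)$, the even part being too small. The structure constants depend only on the superdimension $M=m-2n$, so that a Grassmann algebra behaves like a polynomial algebra in negative dimension, see also \cite{DBE}. We use the case $m=0$ in an extremal problem which is not considered in those papers.

Let $\Phi$ be a state of $N$ fermions in $d$ modes, that is, a unit vector in $\Lambda^N\mC^d$. Let $\Gamma_K(\Phi)$ be its $K$-particle reduced density matrix, normalized to have trace $\binom NK$. Large eigenvalues of $\Gamma_K(\Phi)$ define Yang's off-diagonal long-range order \cite{Y1}, and the problem is how large they can be. For $N$ and $d$ even, Yang proved that the maximum for $K=2$ is $N(d-N+2)/(2d)$. It is attained by the \emph{pairing state}, a power of the symplectic form, which is the fermionic squared radius. The statement that pairing states are extremal for every $K$ is known as Yang's conjecture, see \cite{Y1,Y2}, and \cite{Reu} for a discussion and numerical evidence. If $N-K=2j$, $d-N=2k$ and $i=\lfloor K/2\rfloor$, it reads
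\begin{equation}\label{conj}
\max_\Phi\|\Gamma_K(\Phi)\|=\binom{i+j}{i}\binom{i+k}{i}\Big/\binom{i+j+k}{i}.
\end{equation}
The same number is the square of the best constant in the inequality $\|\alpha\wedge\beta\|\le C\|\alpha\|\|\beta\|$ for forms of degrees $K$ and $N-K$. In that guise the problem was studied by Iwaniec, Kauhanen, Kravetz and Scott \cite{IKKS}, who solved it for several classes of degrees.

The order of growth $N^{\lfloor K/2\rfloor}$ of the left-hand side of \eqref{conj} goes back to Bell \cite{Bell} and Yang \cite{Y2}. Further eigenvalue bounds are in \cite{Col,Sas}. Estimates of the correct order for the Hilbert--Schmidt norm, a question raised in \cite{CLR}, were obtained in \cite{Chr,Vis}. We are not aware of an earlier determination of the exact maximum for any $K\ge4$ with $N$ and $d-N$ both large.

In Theorem \ref{main} we prove \eqref{conj} for every $K$, provided that $2j$ and $2k$ are at least $10^{10}K^5$. This is an exact equality, uniform in the filling fraction $N/d$, and it covers the regime of fixed $K$ and macroscopic $N$ for which the question was posed. Theorem \ref{rigid} shows that the pairing states are the only maximizers. We do not prove the conjecture below the threshold. When $N-K$ or $d-N$ is odd we determine the maximum only up to a factor close to $1$, see Remark \ref{open}.

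The Howe dual pair $(\mathfrak{sp}(2n),\mathfrak{sl}_2)$, which is the case $m=0$ of \cite{Cou}, gives the value \eqref{conj} and the rigidity of the extremals. The induction for the upper bound closes only when forms of odd degree are included. To treat those we let commuting variables appear next to the anticommuting ones. In the presence of many particles and holes, even forms nearly commute with their adjoints, and they can be estimated by an invariant integral over a sphere. The use of the anticommutator for odd forms is due to Bell \cite{Bell}. The averaging over a sphere is familiar from the quantum de Finetti theorem, see \cite{Har}.

We start by fixing notation and recalling the Fischer decomposition. Then we state the main theorem and prove a recursion in the degree, which is sharp for even forms. The next section treats odd forms and completes the induction. In the last two sections we classify the extremal forms and translate the results to density matrices.

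\section{Preliminaries}

\subsection{The Grassmann algebra}

Let $V$ be a Hermitian space of dimension $d$, with inner product antilinear in the first argument. An orthonormal basis $e_1,\dots,e_d$ gives an orthonormal basis $e_S$, $S\subset\{1,\dots,d\}$, of the Grassmann algebra $\Lambda=\Lambda V=\bigoplus_N\Lambda^N$. We write $\ep(\xi)$ for left multiplication by $\xi\in\Lambda$ and put
\[
\iota(\xi)=\ep(\xi)^*,\qquad \xi_S=\iota(e_S)\xi,\qquad \xi_l=\iota(e_l)\xi .
\]
For $\xi\in\Lambda^s$ one has
\begin{equation}\label{count}
\sum_{|S|=t}\|\xi_S\|^2=\binom st\|\xi\|^2 .
\end{equation}
For a unit vector $v\in V$, the operator $n_v=\ep(v)\iota(v)$ is the orthogonal projection onto the forms divisible by $v$. It is also a derivation of $\Lambda$. The image of $1-n_v$ is $\Lambda(v^\perp)$.

The following form of Wick's theorem is the fermionic counterpart of Reznick's identity \cite{Rez}.

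\begin{lemma}\label{wick}
For $\xi,\eta\in\Lambda^s$,
\[
\iota(\xi)\ep(\eta)=\sum_{t=0}^s(-1)^{s-t}\sum_{|S|=t}\ep(\eta_S)\iota(\xi_S).
\]
\end{lemma}
\begin{proof}
Both sides are sesquilinear. We may therefore take $\xi=e_I\wedge\xi'$ and $\eta=e_I\wedge\eta'$, where $e_I,\xi',\eta'$ are monomials in disjoint sets of variables. The left-hand side is
\[
(-1)^{s-|I|}\prod_{l\in I}(1-n_{e_l})\,\ep(\eta')\iota(\xi').
\]
On the right only $S\subset I$ contribute, and $\ep(\eta_S)\iota(\xi_S)=\prod_{l\in I\setminus S}n_{e_l}\,\ep(\eta')\iota(\xi')$. Expanding the product gives the claim.
\end{proof}

For $a+b+c=d$ we define
\[
\lambda(a,b,c)=\max\{\|\alpha\wedge\beta\| : \alpha\in\Lambda^a,\ \beta\in\Lambda^b,\ \|\alpha\|=\|\beta\|=1\}.
\]
A pair of unit forms attaining the maximum is called \emph{extremal}. Clearly $\lambda(a,b,c)\ge1$, and $\lambda(0,b,c)=\lambda(1,b,c)=1$. The reduced density matrix of a unit vector $X\in\Lambda^N$ is the positive operator $\Gamma_K(X)$ on $\Lambda^K$ with
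\[
\langle\xi,\Gamma_K(X)\xi\rangle=\|\iota(\xi)X\|^2 .
\]
Taking adjoints shows that
\begin{equation}\label{dict}
\max_X\|\Gamma_K(X)\|=\lambda(K,N-K,d-N)^2 .
\end{equation}

\subsection{Harmonic analysis in superdimension $-2n$}

Let $\dim V=2n$. A \emph{pairing form} is an element $\theta=\sum_{l=1}^ne_{2l-1}\wedge e_{2l}$, for some orthonormal basis. Up to normalization, $\ep(\theta)$ and $\iota(\theta)$ are the squared radius and the Laplace operator on $\mR^{0|2n}$. With $\mE$ the degree operator they satisfy the $\mathfrak{sl}_2$-relation
\[
[\iota(\theta),\ep(\theta)]=n-\mE .
\]
Put $\cH_s=\Lambda^s\cap\ker\iota(\theta)$. The Fischer decomposition, see \cite[Lemma 2.1]{Cou} or \cite{DBE}, is
\begin{equation}\label{fischer}
\Lambda=\bigoplus_{s=0}^n\bigoplus_{t=0}^{n-s}\theta^t\cH_s .
\end{equation}
For $P\in\cH_s$ the $\mathfrak{sl}_2$-relation gives $\iota(\theta)\theta^tP=t(n-s-t+1)\theta^{t-1}P$. Hence the sum \eqref{fischer} is orthogonal and
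\begin{equation}\label{norms}
\|\theta^tP\|^2=(t!)^2\binom{n-s}{t}\|P\|^2 .
\end{equation}
We write $\theta^{[t]}=\theta^t/\|\theta^t\|$ for $0\le t\le n$.

For real $b,c\ge0$ define
\[
f_l(b,c)=\frac{(2l+b)(2l+c)}{2l(2l+b+c)}=1+\frac{bc}{2l(2l+b+c)},\qquad F_i(b,c)=\prod_{l=1}^if_l(b,c).
\]
The function $f_l$ is nondecreasing in $b$ and $c$, and
\begin{equation}\label{fprop}
f_l(tb,tc)\le t^2f_l(b,c)\quad(t\ge1),\qquad f_l(b,c)\ge\frac{\min(b,c)}{4l}.
\end{equation}
For even arguments we recover the right-hand side of \eqref{conj},
\begin{equation}\label{Fsym}
F_i(2j,2k)=\frac{(i+j)!\,(i+k)!\,(j+k)!}{i!\,j!\,k!\,(i+j+k)!},
\end{equation}
which is symmetric in $i,j,k$.

\begin{lemma}\label{pair}
Let $i\ge1$, $j,k\ge0$ and $n=i+j+k$. For $\beta\in\Lambda^{2j}$,
\[
\|\theta^{[i]}\wedge\beta\|^2\le F_i(2j,2k)\|\beta\|^2,
\]
with equality if and only if $\beta$ is a multiple of $\theta^{[j]}$.
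\end{lemma}
\begin{proof}
The summands of \eqref{fischer} in degree $2j$ are the spaces $\theta^{j-s}\cH_{2s}$. Multiplication by $\theta^{[i]}$ keeps them orthogonal. By \eqref{norms} it multiplies the squared norm on the $s$-th summand by
\[
\binom{i+j-s}{i}\binom{n-j-s}{i}\Big/\binom ni .
\]
This equals $F_i(2j,2k)$ for $s=0$ and is strictly smaller for $s>0$.
\end{proof}

For arbitrary $a,b,c$ put $i=\lfloor a/2\rfloor$, $j=\lfloor b/2\rfloor$ and $k=\lfloor c/2\rfloor$. Take $\theta^{[i]}$ and $\theta^{[j]}$ on a subspace of dimension $2(i+j+k)$, and correct the parities by multiplying with orthonormal vectors from its complement. This shows
\begin{equation}\label{lower}
\lambda(a,b,c)^2\ge F_i(2j,2k).
\end{equation}

\begin{remark}
With $(x)_t$ the rising factorial, $F_i(2j,2k)$ is the value at $M=-2n$ of
\[
\binom{i+j}{i}\frac{(M/2)_{i+j}}{(M/2)_i(M/2)_j}.
\]
For a positive integer $M$ the same expression is $\|r^{2i+2j}\|^2/(\|r^{2i}\|^2\|r^{2j}\|^2)$, for the Fischer norm on polynomials on $\mR^M$.
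\end{remark}

\section{The norm of the exterior product}

Our aim is to show that \eqref{lower} is sharp.

\begin{theorem}\label{main}
Let $a\ge0$ and $b,c\ge10^{10}a^5$. Then
\[
\lambda(a,b,c)^2\le F_{\lfloor a/2\rfloor}(b,c),
\]
with equality if $b$ and $c$ are even.
\end{theorem}

The proof is an induction on $a$. Since $F_{\lfloor a/2\rfloor}$ gains one factor for every two degrees, there are two problems.
\begin{itemize}
\item \textbf{P1}: The step from degree $2i-1$ to degree $2i$ must cost no more than the factor $f_i(b,c)$.
\item \textbf{P2}: The step from degree $2i$ to degree $2i+1$ must cost nothing.
\end{itemize}
Problem \textbf{P1} is solved in Theorem \ref{step}, without any restriction on $b$ and $c$. Problem \textbf{P2} is solved in Theorem \ref{odd}. Both rest on the variational equations of an extremal pair.

\begin{lemma}\label{crit}
Let $(\alpha,\beta)$ be extremal, $\lambda=\lambda(a,b,c)$ and $\Phi=\lambda^{-1}\alpha\wedge\beta$. For all $\alpha'\in\Lambda^a$ and $\beta'\in\Lambda^b$,
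\begin{equation}\label{EL}
\langle\Phi,\alpha'\wedge\beta\rangle=\lambda\langle\alpha,\alpha'\rangle,\qquad
\langle\Phi,\alpha\wedge\beta'\rangle=\lambda\langle\beta,\beta'\rangle .
\end{equation}
If $v$ is a unit vector, $x=\|n_v\alpha\|^2$ and $y=\|n_v\beta\|^2$, then $\|n_v\Phi\|^2=x+y$.
\end{lemma}
\begin{proof}
The functional $\alpha'\mapsto\langle\Phi,\alpha'\wedge\beta\rangle$ has norm at most $\lambda$ and takes the value $\lambda$ at the unit vector $\alpha$. This gives the first equation, and the second follows in the same way. As $n_v$ is a derivation,
\[
\lambda\|n_v\Phi\|^2=\langle\Phi,n_v\alpha\wedge\beta\rangle+\langle\Phi,\alpha\wedge n_v\beta\rangle=\lambda(x+y).\qedhere
\]
\end{proof}

\begin{theorem}\label{step}
For $a\ge1$, $b,c\ge0$ and $d=a+b+c$,
\begin{equation}\label{rec}
\lambda(a,b,c)^2\le\frac{(a+b)(a+c)}{ad}\,\lambda(a-1,b,c)^2 .
\end{equation}
Suppose that $b,c\ge1$ and that equality holds. Then for every extremal pair $(\alpha,\beta)$ and every unit vector $v$,
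\[
\|n_v\alpha\|^2=a/d,\qquad \|n_v\beta\|^2=b/d,
\]
and the normalizations of $\iota(v)\alpha$ and $(1-n_v)\beta$ form an extremal pair in $\Lambda(v^\perp)$.
\end{theorem}
\begin{proof}
We use the notation of Lemma \ref{crit} and put $\mu=\lambda(a-1,b,c)^2/\lambda^2$. The factor in \eqref{rec} equals $1+bc/(ad)$. If $\mu\ge1$, the inequality therefore holds, and it is strict for $b,c\ge1$. So assume $\mu<1$.

Equation \eqref{EL} gives
\[
\lambda x=\langle\Phi,n_v\alpha\wedge\beta\rangle=\langle\iota(v)\Phi,\ \iota(v)\alpha\wedge(1-n_v)\beta\rangle .
\]
The forms $\iota(v)\Phi$, $\iota(v)\alpha$ and $(1-n_v)\beta$ lie in $\Lambda(v^\perp)$. Their squared norms are $x+y$, $x$ and $1-y$. It follows that
\begin{equation}\label{xy}
x\le\mu(1-y)(x+y),\qquad\text{that is,}\qquad x\le g(y):=\frac{\mu y(1-y)}{1-\mu+\mu y}.
\end{equation}
With $t=1-\mu+\mu y$ we have $\mu g=2-\mu-t-(1-\mu)/t$. Hence $g$ is strictly concave on $[0,1]$.

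Let $v$ run through an orthonormal basis. The averages of $x$ and $y$ are $a/d$ and $b/d$, so Jensen's inequality gives $a/d\le g(b/d)$. This is equivalent to $ad\le\mu(a+b)(a+c)$, which is \eqref{rec}. Equality forces $y=b/d$, $x=a/d$ and equality in \eqref{xy}, for every vector of every orthonormal basis. This proves the last statement.
\end{proof}

For $a=2i$ the factor in \eqref{rec} is $f_i(b,c)$, so \textbf{P1} is solved. The case $a=2$ is Yang's bound for $\Gamma_2$.

\section{Forms of odd degree}

\subsection{The divisibility theorem}

The next theorem solves \textbf{P2}. Its proof occupies most of this section.

\begin{theorem}\label{odd}
Let $a=2i+1\ge3$ and $b,c\ge10^{10}a^5$. Suppose that Theorem \ref{main} holds in all degrees smaller than $a$. Then for every extremal pair $(\alpha,\beta)$ there is a unit vector $e$ such that
\[
\alpha=e\wedge\alpha'\qquad\text{with}\qquad\alpha',\beta\in\Lambda(e^\perp).
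\]
In particular $\lambda(a,b,c)=\lambda(a-1,b,c)$.
\end{theorem}

We work under these hypotheses until the theorem is proved, and we put
\[
B=\min(b,c),\quad F=F_i(b,c),\quad \sigma=a^3/B,\quad r=100(a+1),\quad p=1000r .
\]
Then $\sigma\le10^{-10}a^{-2}$ and $r\le134a$. A degree $N$ is called \emph{admissible} if $|N-b|\le ap$. First we record what the induction hypothesis says in admissible degrees.

\begin{lemma}\label{apriori}
Let $N$ be admissible, $X\in\Lambda^N$ and $\xi\in\Lambda^s$ with $s\le2i$. Then
\[
\|\iota(\xi)X\|^2\le1.01\,F\,(2a/B)^{i-\lfloor s/2\rfloor}\,\|\xi\|^2\|X\|^2 .
\]
\end{lemma}
\begin{proof}
The best constant is $\lambda(s,b',c')^2$, with $b'=N-s$ and $c'=d-N$. These numbers differ from $b$ and $c$ by at most $D=a(p+1)\le1.4\cdot10^5a^2$. Since $a^5-(a-1)^5\ge a^4$, both are at least $10^{10}(a-1)^5$, so Theorem \ref{main} applies. With $l=\lfloor s/2\rfloor$, the first inequality in \eqref{fprop} gives
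\[
\lambda(s,b',c')^2\le F_l(b',c')\le(1+D/B)^{a}F_l(b,c)\le1.01\,F_l(b,c).
\]
By the second inequality in \eqref{fprop}, each of the $i-l$ factors of $F/F_l(b,c)$ is at least $B/(2a)$.
\end{proof}

\subsection{Even forms as commuting variables}

For a unit vector $X$ of degree $b$ or $a+b$, define the positive operator
\[
G_X=F^{-1}\Gamma_{2i}(X)\qquad\text{on }\Lambda^{2i}.
\]
By Lemma \ref{apriori} each eigenvalue of $G_X$ is at most $1.01$. The following lemma shows that nearly the same bound holds for the \emph{sum} of many eigenvalues.

\begin{lemma}\label{kyfan}
The sum of the $r$ largest eigenvalues of $G_X$ is at most $1.03$. Consequently, if $R$ is an operator on $\Lambda^{2i}$ with $0\le R\le x\le1$ and $\Tr R\le a+1$, then
\begin{equation}\label{RG}
\Tr(RG_X)\le x+0.05 .
\end{equation}
\end{lemma}
\begin{proof}
Let $\eta_1,\dots,\eta_r$ be orthonormal eigenvectors for the $r$ largest eigenvalues, and let $h$ be the sum of those eigenvalues. The operators $A_l=F^{-1/2}\iota(\eta_l)$ commute with each other, since they have even degree. Put $H=\sum_lA_l^*A_l$, so that $h=\langle X,HX\rangle$.

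We first estimate the commutators with the adjoints. By Lemma \ref{wick},
\[
[A_l,A_k^*]=F^{-1}\sum_{t=1}^{2i}(-1)^t\sum_{|S|=t}\ep\big((\eta_k)_S\big)\,\iota\big((\eta_l)_S\big).
\]
Apply Lemma \ref{apriori}, equation \eqref{count} and the Cauchy--Schwarz inequality to the matrix elements. In every admissible degree we obtain
\begin{equation}\label{comm}
\begin{split}
\|[A_l,A_k^*]\|&\le1.01\sum_{t=1}^{2i}\binom{2i}{t}\Big(\frac{2a}{B}\Big)^{\lceil t/2\rceil}
=1.01\sum_{u\ge1}\binom{a}{2u}\Big(\frac{2a}{B}\Big)^{u}\\
&\le1.01\sum_{u\ge1}\sigma^u\le2\sigma .
\end{split}
\end{equation}

For a word $w=(w_1,\dots,w_s)$ in $\{1,\dots,r\}$ put $A_w=A_{w_1}\cdots A_{w_s}$, and let
\[
\mu_s=\sum_{|w|=s}\|A_wX\|^2 .
\]
Thus $\mu_0=1$ and $\mu_1=h$. For $s\le p$ the degree of $A_wX$ is admissible. Let $Y=A_wX$ with $|w|=s\le p-2$. Writing $A_k^*A_kA_l=(A_lA_k^*-[A_l,A_k^*])A_k$ and using \eqref{comm}, we find
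\[
\sum_{k,l}\|A_kA_lY\|^2=\|HY\|^2-\sum_{k,l}\langle A_lY,[A_l,A_k^*]A_kY\rangle\ge\|HY\|^2-2r\sigma\langle Y,HY\rangle .
\]
Now sum over $w$. The Cauchy--Schwarz inequality gives $\mu_{s+1}^2\le\mu_s\sum_w\|HA_wX\|^2$. Therefore, as long as $\mu_{s+1}>0$,
\[
\frac{\mu_{s+2}}{\mu_{s+1}}\ge\frac{\mu_{s+1}}{\mu_s}-2r\sigma .
\]
We have $2pr\sigma=2000r^2\sigma\le0.004$, and we may assume $h>0.004$. By induction all the ratios are positive, and
\begin{equation}\label{mulow}
\mu_p\ge(h-0.004)^p .
\end{equation}

For an upper bound, let $du$ be the invariant probability measure on the unit sphere of $\mC^r$. The operator $\int u^{\otimes p}(u^{\otimes p})^*du$ is $U(r)$-invariant, has trace $1$, and is supported on the irreducible module of symmetric tensors. It is therefore the projection onto that module divided by $\binom{p+r-1}{p}$. Since $A_wX$ is symmetric in the letters of $w$,
\[
\mu_p=\binom{p+r-1}{p}\int\Big\|\Big(\sum_lu_lA_l\Big)^pX\Big\|^2du .
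\]
Here $\sum_lu_lA_l=F^{-1/2}\iota(\sum_l\bar u_l\eta_l)$, and $\sum_l\bar u_l\eta_l$ is a unit form. By Lemma \ref{apriori} the integrand is at most $1.01^p$. Moreover
\[
\binom{p+r-1}{p}^{1/p}\le\big(1001\exp(1)\big)^{1/1000}<1.008 .
\]
Comparison with \eqref{mulow} gives $h\le0.004+1.01\cdot1.008<1.03$.

All the other eigenvalues of $G_X$ are at most $1.03/r$. Computing the trace in an eigenbasis of $G_X$, we get
\[
\Tr(RG_X)\le1.03\,x+1.03\,(a+1)/r\le x+0.05 .\qedhere
\]
\end{proof}

To a unit form $\xi\in\Lambda^a$ we associate the operator
\[
R_\xi=\sum_{l=1}^d\xi_l\,\langle\xi_l,\cdot\rangle\qquad\text{on }\Lambda^{2i}.
\]
It does not depend on the orthonormal basis. We may choose the basis so that the forms $\xi_l$ are mutually orthogonal, and then the nonzero eigenvalues of $R_\xi$ are the nonzero numbers $\|\xi_l\|^2$. Hence $0\le R_\xi\le1$ and $\Tr R_\xi=a$.

\begin{lemma}\label{anti}
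For a unit form $\xi\in\Lambda^a$ and a unit vector $X$ of degree $b$ or $a+b$,
\[
\|\ep(\xi)X\|^2+\|\iota(\xi)X\|^2\le F\big(\Tr(R_\xi G_X)+0.01\big).
\]
\end{lemma}
\begin{proof}
Since $a$ is odd, Lemma \ref{wick} shows that the left-hand side equals
\[
\sum_{t=1}^a(-1)^{t+1}\sum_{|S|=t}\|\iota(\xi_S)X\|^2 .
\]
The term $t=1$ is $F\Tr(R_\xi G_X)$, and the terms with $t$ even are nonpositive. By Lemma \ref{apriori} and \eqref{count}, the remaining terms add up to at most
\[
1.01\,F\sum_{u\ge1}\binom{a}{2u+1}\Big(\frac{2a}{B}\Big)^u\le2a\sigma F\le0.01\,F .\qedhere
\]
\end{proof}

\subsection{Completion of the induction}

\begin{proof}[Proof of Theorem \ref{odd}]
Let $(\alpha,\beta)$ be extremal, $\lambda=\lambda(a,b,c)$ and $\Phi=\lambda^{-1}\alpha\wedge\beta$. Throughout the proof $X$ stands for either $\beta$ or $\Phi$. Equations \eqref{lower} and \eqref{fprop} give
\begin{equation}\label{lam}
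\lambda^2\ge(1-1/B)^{2i}F\ge0.99\,F .
\end{equation}
We have $\|\ep(\alpha)\beta\|=\lambda$ and $\|\iota(\alpha)\Phi\|\ge\langle\beta,\iota(\alpha)\Phi\rangle=\lambda$. So Lemma \ref{anti} yields
\begin{equation}\label{big}
\Tr(R_\alpha G_X)\ge0.98 .
\end{equation}
Choose the basis so that the forms $\alpha_l=\iota(e_l)\alpha$ are mutually orthogonal and the numbers $x_l=\|\alpha_l\|^2$ are nonincreasing. By \eqref{RG} and \eqref{big}, $x_1\ge0.93$.

We claim that $x_2$ is small. Write $n_{e_1}n_{e_2}\alpha=e_1\wedge e_2\wedge\zeta$, with $\zeta\in\Lambda^{2i-1}$ and $\|\zeta\|\le1$. Use \eqref{EL}, and then Lemma \ref{apriori} for the adjoint of $\ep(\zeta)$. This gives
\[
\lambda\|n_{e_1}n_{e_2}\alpha\|^2\le\|\zeta\wedge\beta\|\le\big(1.01\,F\cdot2a/B\big)^{1/2}\le0.01\,\lambda .
\]
Since $n_{e_1}n_{e_2}\ge n_{e_1}+n_{e_2}-1$, we get $x_1+x_2\le1.01$, and so $x_2\le0.08$.

Put $e=e_1$ and $\eta=\alpha_1/\|\alpha_1\|$, and let $\Pi$ be the orthogonal projection onto $\mC\eta$. Then $0\le R_\alpha-x_1\Pi\le0.08$. From \eqref{RG} and \eqref{big} we conclude that
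\begin{equation}\label{eta}
\Tr(\Pi G_X)\ge0.98-0.13=0.85 .
\end{equation}

Write $\alpha=e\wedge\alpha_1+\alpha_0$, with $\alpha_0=(1-n_e)\alpha$. Suppose that $\alpha_0\ne0$ and put $\xi=\alpha_0/\|\alpha_0\|$. We have $\iota(e)\alpha_0=0$, and for $l>1$
\[
\iota(e_l)\alpha_0=\alpha_l+e\wedge\iota(e_l)\alpha_1 .
\]
Both terms on the right are orthogonal to $\alpha_1$, the second because $\alpha_1\in\Lambda(e^\perp)$. So the image of $R_\xi$ is orthogonal to $\eta$. Hence $0\le R_\xi+\Pi\le1$, and this operator has trace $a+1$. Equations \eqref{RG} and \eqref{eta} give $\Tr(R_\xi G_X)\le1.05-0.85=0.2$. By Lemma \ref{anti},
\begin{equation}\label{small}
\|\ep(\xi)\beta\|^2\le0.21\,F,\qquad\|\iota(\xi)\Phi\|^2\le0.21\,F .
\end{equation}

Finally we use the variational equation in the direction $\xi$. The operator $\ep(\xi)$ commutes with $n_e$, so
\[
\lambda\|\alpha_0\|=\langle\Phi,\xi\wedge\beta\rangle=\langle\iota(\xi)\Phi,n_e\beta\rangle+\langle(1-n_e)\Phi,\ep(\xi)\beta\rangle .
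\]
By Lemma \ref{crit},
\begin{equation}\label{balance}
\|n_e\beta\|^2+\|(1-n_e)\Phi\|^2=1-x_1=\|\alpha_0\|^2 .
\end{equation}
Apply the Cauchy--Schwarz inequality and cancel $\|\alpha_0\|$. With \eqref{small} we obtain
\[
\lambda^2\le\|\iota(\xi)\Phi\|^2+\|\ep(\xi)\beta\|^2\le0.42\,F,
\]
which contradicts \eqref{lam}.

Therefore $\alpha_0=0$, and \eqref{balance}, which holds in either case, gives $n_e\beta=0$. So $\alpha=e\wedge\alpha_1$ with $\alpha_1,\beta\in\Lambda(e^\perp)$, and $\lambda=\|\alpha_1\wedge\beta\|\le\lambda(a-1,b,c)$. The opposite inequality follows by multiplying an extremal form of degree $a-1$ on $e^\perp$ by $e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $a\le1$ both sides equal $1$. Let $a\ge2$ and assume the theorem in smaller degrees. If $a=2i$, Theorem \ref{step} gives
\[
\lambda(a,b,c)^2\le f_i(b,c)F_{i-1}(b,c)=F_i(b,c).
\]
If $a=2i+1$, Theorem \ref{odd} gives $\lambda(a,b,c)^2=\lambda(2i,b,c)^2\le F_i(b,c)$. Equality for even $b$ and $c$ follows from \eqref{lower}.
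\end{proof}

\section{The extremal forms}

The Fischer decomposition now shows that the powers of the squared radius are the only extremals.

\begin{theorem}\label{rigid}
Let $a\ge2$ and $i=\lfloor a/2\rfloor$, and let $b=2j$ and $c=2k$ be at least $10^{10}a^5$. Up to phases, the extremal pairs are exactly the following:
\begin{itemize}
\item for $a$ even, $(\theta^{[i]},\theta^{[j]})$, with $\theta$ a pairing form on $V$;
\item for $a$ odd, $(e\wedge\theta^{[i]},\theta^{[j]})$, with $e$ a unit vector and $\theta$ a pairing form on $e^\perp$.
\end{itemize}
\end{theorem}
\begin{proof}
These pairs are extremal by Lemma \ref{pair} and Theorem \ref{main}. We prove the converse by induction on $a$. For odd $a$ it follows from Theorem \ref{odd} and the case $a-1$.

Let $a=2i$ and $n=i+j+k$, and let $(\alpha,\beta)$ be extremal. By Lemma \ref{pair} it suffices to show that $\alpha$ is a multiple of the $i$-th power of a pairing form. By Theorem \ref{main} equality holds in \eqref{rec}. Thus for every unit vector $v$,
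\[
\|n_v\alpha\|^2=i/n,\qquad\|n_v\beta\|^2=j/n .
\]

If $i=1$, use the unitary normal form of a skew-symmetric matrix to write $\alpha=\sum_ls_le_{2l-1}\wedge e_{2l}$ with $s_l\ge0$. Then $s_l^2=1/n$ for all $l$, as required.

If $i\ge2$, fix a unit vector $v$. Theorem \ref{step} and the induction hypothesis provide a unit vector $e\perp v$ and a pairing form $\theta$ on $W=\{v,e\}^\perp$ such that
\[
\iota(v)\alpha\in\mC\,e\wedge\theta^{[i-1]},\qquad(1-n_v)\beta\in\mC\,\theta^{[j]} .
\]
Write
\[
\alpha=\alpha_{00}+v\wedge\alpha_{10}+e\wedge\alpha_{01}+v\wedge e\wedge\alpha_{11},
\]
with coefficients in $\Lambda W$. The form of $\iota(v)\alpha$ shows that $\alpha_{10}=0$ and $\alpha_{11}\in\mC\theta^{[i-1]}$. Since $\|n_e\alpha\|=\|n_v\alpha\|$, also $\alpha_{01}=0$. Hence $\|\alpha_{11}\|^2=i/n$ and $\|\alpha_{00}\|^2=1-i/n$.

By Lemma \ref{crit}, the form $\alpha_{00}\wedge(1-n_v)\beta=(1-n_v)(\alpha\wedge\beta)$ has squared norm $F_i(2j,2k)\,k/n$. With \eqref{Fsym} we find
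\[
\frac{\|\theta^{[j]}\wedge\alpha_{00}\|^2}{\|\alpha_{00}\|^2}=F_i(2j,2k)\,\frac{kn}{(n-i)(n-j)}=F_j(2i,2k-2).
\]
This is the case of equality in Lemma \ref{pair} on $W$, so $\alpha_{00}\in\mC\theta^{[i]}$. Up to a phase we therefore have
\[
\alpha=\sqrt{1-i/n}\;\theta^{[i]}+u\sqrt{i/n}\;v\wedge e\wedge\theta^{[i-1]},\qquad|u|=1 .
\]
By \eqref{norms} the right-hand side is $(\theta+u\,v\wedge e)^{[i]}$, and $\theta+u\,v\wedge e$ is a pairing form on $V$.
\end{proof}

\section{Reduced density matrices}

We translate the results by means of \eqref{dict}.

\begin{theorem}\label{yang}
Let $K\ge1$ and $i=\lfloor K/2\rfloor$. Suppose that $N-K$ and $d-N$ are at least $10^{10}K^5$. Then every unit vector $\Phi\in\Lambda^N\mC^d$ satisfies
\[
\|\Gamma_K(\Phi)\|\le\prod_{l=1}^i\frac{(2l+N-K)(2l+d-N)}{2l\,(2l+d-K)} .
\]
If $N-K$ and $d-N$ are even, the bound is attained, so \eqref{conj} holds. If moreover $K\ge2$, it is attained exactly by the following states, up to a phase:
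\begin{itemize}
\item for $K$ even, $\theta^{[N/2]}$, with $\theta$ a pairing form on $\mC^d$;
\item for $K$ odd, $e\wedge\theta^{[(N-1)/2]}$, with $e$ a unit vector and $\theta$ a pairing form on $e^\perp$.
\end{itemize}
For an infinite-dimensional one-particle space and even $N-K\ge10^{10}K^5$,
\[
\sup_\Phi\|\Gamma_K(\Phi)\|=\binom{\lfloor N/2\rfloor}{\lfloor K/2\rfloor}.
\]
\end{theorem}
\begin{proof}
The bound and its sharpness follow from Theorem \ref{main}. A state attains the maximum if and only if $\langle\Phi,\alpha\wedge\beta\rangle=\lambda(K,N-K,d-N)$ for some unit forms $\alpha$ and $\beta$. This means that $\Phi$ is the normalized product of an extremal pair, so Theorem \ref{rigid} applies.

In infinite dimension the exterior product is bounded in fixed degrees, and forms in finitely many variables are dense. The supremum is therefore the limit of $F_i(N-K,c)$ as $c\to\infty$. This limit is the stated binomial coefficient.
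\end{proof}

\begin{remark}
The extremal forms can be chosen real, so for even $b$ and $c$ Theorem \ref{main} also gives the best constant for real forms, which is the setting of \cite{IKKS}. Furthermore $\lambda(a,b,c)$ is the maximum of $\|\alpha\wedge\beta\wedge\gamma\|$ over unit forms of degrees $a,b,c$. It is thus symmetric in its arguments, and any one of the three degrees may play the role of the small one.
\end{remark}

\begin{remark}\label{open}
Two cases are not settled here. If $b$ or $c$ is odd, Theorem \ref{main} and \eqref{lower} determine $\lambda(a,b,c)^2$ only up to a factor $(1-1/\min(b,c))^{-a}$. Below the threshold $10^{10}a^5$, which we have not tried to optimize, we do not prove the conjecture. Theorem \ref{step} does hold in all degrees. It reduces the whole of \eqref{conj} to the equality $\lambda(2i+1,2j,2k)=\lambda(2i,2j,2k)$ for all $i,j,k$.
\end{remark}

\end{document}
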